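\documentclass[11pt,a4paper]{article}

\usepackage[english]{babel}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[left=1.2in,top=1.2in,right=1.2in,bottom=1.2in,nohead]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\CR}{\mathtt{cr}}
\newcommand{\OCR}{\mathtt{ocr}}
\newcommand{\AC}{\mathtt{ac}}
\newcommand{\val}{\mathtt{val}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\List}{\operatorname{List}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\eps}{\varepsilon}
\def\DEF#1{\textbf{\emph{#1}}}

\begin{document}

\title{Polylogarithmic Hardness of Approximation\\ for Crossing Number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
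We show that, for every $\eps>0$, the crossing number of $N$-vertex graphs cannot be
approximated within a factor $(\log N)^{1/10-\eps}$ in polynomial time, unless NP has
quasi-polynomial time algorithms. The same holds for the pair and odd crossing numbers.
\end{abstract}

\section{Introduction}

In a \DEF{drawing} of a graph $G$, the vertices are distinct points of the plane, and each
edge is a simple polygonal arc that joins its ends and avoids all other vertices.
A \DEF{crossing} is a point interior to two edges. As usual, we assume that there are finitely
many crossings and that at each of them exactly two edges meet and pass through each other.
The \DEF{crossing number} $\CR(G)$ is the smallest number of crossings in a drawing of $G$.
We are concerned with the following problem.
\begin{quote}
	{\sc CrossingNumber}.\\
	\emph{Instance:} A simple graph $G$ with $N$ vertices.\\
	\emph{Feasible solutions:} All drawings of $G$.\\
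	\emph{Measure:} The number of crossings.\\
	\emph{Goal:} Minimization.
\end{quote}
The problem is NP-hard~\cite{GJ}, even for cubic graphs~\cite{Hli}, for planar graphs with one
additional edge~\cite{CM}, and for graphs of bounded pathwidth~\cite{HK}.
Amb\"uhl et al.~\cite{AMS} excluded an approximation scheme, assuming that NP has no randomized
subexponential algorithms. Cabello~\cite{Cab} proved that, for some constant $c_0>1$, a
$c_0$-approximation is NP-hard, even for cubic graphs. He expressed doubt that any constant
factor is achievable, and observed that his source problem, {\sc MultiwayCut}, cannot
lead beyond a constant.

Recent manuscripts of OpenAI show that {\sc MinUnCut}~\cite{OAuncut} and
{\sc UniformSparsestCut}~\cite{OAsparse} are NP-hard to approximate within every constant factor.
Bonnet~\cite{Bon} has transferred the second result to treewidth, {\sc LinearArrangement} and
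related problems. The first one can be transferred to {\sc CrossingNumber} with the
construction of Section~\ref{sec:crossing}. These statements concern fixed factors, and we know
of no published lower bound for {\sc CrossingNumber} that grows with $N$.

In this paper we prove such a bound: a $(\log N)^{1/10-\eps}$-approximation for
{\sc CrossingNumber} would put NP in deterministic quasi-polynomial time (Theorem~\ref{thm:main}).
With constant parameters, the same reduction excludes every constant factor under P$\not=$NP.
The only hardness result that we use is the classical one for {\sc LabelCover}.
Our graphs have vertices of large degree, so we do not improve Cabello's theorem in the cubic case.

The reduction has two steps. The first one produces a cut problem whose vertices are the cells
of hyperplane arrangements, with one hyperplane for each locally consistent labeling.
A cheap cut has small Gaussian perimeter, and its boundary lies on these hyperplanes.
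Its smoothed gradient is therefore a combination of consistent labelings with small total weight,
and from this we decode. The second step encodes the cut as the two sides of a heavy cycle.

Several ideas come from earlier work. Giving each pair of provers its own constraint is a device
used by Chuzhoy and Naor~\cite{CN}, in the spirit of Feige's multi-prover system~\cite{Fei}.
Closest to our first step is OpenAI's proof for {\sc VertexCover}~\cite{OAvc}. It uses this
system, resamples the constraints of one prover, and extracts lists from a gradient that lies in
the convex hull of the consistent labelings. There the convex hull comes from a Lipschitz
condition, while here it comes from the arrangement. Cuts of spaces of local real functions
appear in~\cite{OAsparse}, and Gaussian halfspaces serve as codewords in~\cite{EM}.
In the second step, the heavy frame follows Cabello~\cite{Cab}, and Buchin et al.~\cite{BBB}
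had used flips to encode {\sc MinUnCut} in tanglegrams.

On the algorithmic side, Chuzhoy and Tan~\cite{CT} give a randomized approximation with factor
$2^{O((\log N)^{7/8}\log\log N)}\poly(\Delta)$ for graphs of maximum degree $\Delta$.

\section{Preliminaries}
\label{sec:prelim}

\paragraph{Edge weights.}
If the edges of a graph $H$ have positive integer weights, a crossing between edges of weights $w$
and $w'$ is counted $ww'$ times. Let $H^*$ be the simple unweighted graph in which each edge of
weight $w$ is replaced by $w$ internally disjoint paths of length two.
Then $\CR(H^*)=\CR(H)$; see~\cite[Section~2]{Cab}.

\paragraph{Antipodal cuts.}
Our intermediate problem is the symmetric form of {\sc MinUnCut} used in~\cite{ACMM}.
\begin{quote}
	{\sc AntipodalCut}.\\
	\emph{Instance:} An edge-weighted graph $J$ whose vertices are split into pairs $\{v,\bar v\}$.\\
	\emph{Feasible solutions:} Sets $S$ that contain exactly one vertex of each pair.\\
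	\emph{Measure:} Total weight of the edges with exactly one end in $S$.\\
	\emph{Goal:} Minimization.
\end{quote}
We call such a set $S$ an \DEF{antipodal cut} and write $\AC(J)$ for the optimum.

\paragraph{Label cover.}
An instance $\Gamma$ of {\sc LabelCover} consists of a bipartite multigraph with edge set $E$, an
alphabet $\Sigma$, and a nonempty relation $R_e\subseteq\Sigma^2$ for each $e\in E$.
A labeling of the vertices by $\Sigma$ satisfies $e$ if the labels of the left and right ends of $e$
form a pair in $R_e$. The largest fraction of edges satisfied by one labeling is $\val(\Gamma)$.
The PCP theorem~\cite{ALMSS,AS} and parallel repetition~\cite{Raz} give the following.

\begin{theorem}
\label{thm:lc}
	Given a {\sc 3Sat} formula of size $n$ and an integer $\rho\ge1$, one can compute in time
	$n^{O(\rho)}$ an instance $\Gamma$ with $|E|\le n^{O(\rho)}$ and $|\Sigma|\le 2^{O(\rho)}$
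	such that $\val(\Gamma)=1$ if the formula is satisfiable, and $\val(\Gamma)\le2^{-\rho}$ otherwise.
\end{theorem}

\paragraph{Dimension reduction.}
We need the Johnson--Lindenstrauss lemma in its deterministic form~\cite{EIO}.

\begin{theorem}
\label{thm:jl}
	Given a set $\mathcal W$ of at least two rational vectors in a Euclidean space, one can compute in
	polynomial time a rational linear map $\Pi$ into $\RR^d$, with $d=O(\log|\mathcal W|)$, such that
	$\frac12\|w\|\le\|\Pi w\|\le2\|w\|$ for all $w\in\mathcal W$.
\end{theorem}

\paragraph{Gaussian space.}
Let $\gamma$ be the standard Gaussian measure on $\RR^d$. Random vectors named $g$ and $\xi$ are
independent and have law $\gamma$. For a bounded function $f\colon\RR^d\to\RR$ and $0<\alpha<1$, the
\DEF{smoothed gradient} of $f$ is
\[
	Y_\alpha f(g)~=~\EE_\xi\bigl[f(\sqrt{1-\alpha}\,g+\sqrt\alpha\,\xi)\,\xi\bigr]~\in~\RR^d.
\]
The coordinates of $\xi$ are orthonormal, so Bessel's inequality gives
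\begin{equation}
\label{eq:bessel}
	\|Y_\alpha f(g)\|^2~\le~\EE_\xi\bigl[f(\sqrt{1-\alpha}\,g+\sqrt\alpha\,\xi)^2\bigr].
\end{equation}
Let $f=\sum_{j\ge0}f_j$ be the Hermite decomposition of $f$ by degree; see~\cite[Chapter~11]{OD}.
The function $g\mapsto\EE_\xi f(\sqrt{1-\alpha}\,g+\sqrt\alpha\,\xi)$ equals $\sum_j(1-\alpha)^{j/2}f_j$,
and its gradient is $\sqrt{(1-\alpha)/\alpha}\;Y_\alpha f$. As $\EE\|\nabla f_j\|^2=j\,\EE f_j^2$, we get
$\EE_g\|Y_\alpha f(g)\|^2=\alpha\sum_{j\ge1}j(1-\alpha)^{j-1}\EE f_j^2$. Therefore
\begin{equation}
\label{eq:var}
	\int_0^1\EE_g\|Y_\alpha f(g)\|^2\,\frac{d\alpha}{\alpha}~=~\sum_{j\ge1}\EE f_j^2~=~\operatorname{Var}f .
\end{equation}

\paragraph{Notation.}
We write $[k]=\{1,\dots,k\}$. Random elements of finite sets are uniform unless stated otherwise.
Quasi-polynomial time means time $2^{(\log n)^{O(1)}}$ on inputs of size $n$.

\section{From Label Cover to Antipodal Cut}
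\label{sec:cut}

Let $C\ge2$ be an integer; it will be the gap, up to a constant factor. We set
\[
	\ell=\lceil\ln(4C)\rceil,\qquad L=64\ell C,\qquad \tau=\frac1{100\ell L},\qquad
	t=(10^4\ell L)^2,\qquad b=2^{25}\ell^2C .
\]
Let $r$ be the smallest positive even integer with $(7/8)^r<1/(100\ell L^2)$, and put
\[
	k=rb^2,\qquad \Lambda=2rk^{r+1}L/\tau .
\]
Let $\rho$ be the smallest integer with $2^\rho>32\ell\Lambda^2$. Then
\[
	r=O(\ell),\qquad k=O(\ell^5C^2),\qquad t=O(\ell^4C^2),\qquad \rho=O(\ell^2).
\]
Throughout the section, $\Gamma$ is the instance given by Theorem~\ref{thm:lc} for this $\rho$.

\paragraph{Queries and answers.}
There are $k$ provers. A \DEF{query} $Q$ consists of an edge $e_{ij}=e_{ji}\in E$ for each pair $i<j$
in $[k]$. Prover $i$ holds its left end and prover $j$ holds its right end.
For $i\in[k]$, the random query $Q^i$ is obtained from $Q$ by \DEF{resampling} prover $i$:
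independently for each $j\ne i$, we replace $e_{ij}$ by a random edge incident to the end held by $j$.
The vertices held by the provers other than $i$ do not change.

Let $A=\Sigma^{k-1}$. An \DEF{answer} is a tuple $x=(x_1,\dots,x_k)\in A^k$, where
$x_i=(x_{ij})_{j\ne i}$ and $x_{ij}$ is a label for the end of $e_{ij}$ held by $i$. The set of answers
that are consistent for $Q$ is
\[
	X_Q~=~\{x\in A^k\mid (x_{ij},x_{ji})\in R_{e_{ij}}\text{ for all }i<j\}.
\]
It is nonempty. We put $s=\log_2(2|A|^k)=O(k^2\rho)$.

\paragraph{Answers as vectors.}
An \DEF{atom} is a pair $(I,a)\in[k]^r\times A^r$. We consider the real functions on atoms, with the
inner product
\[
	\langle u,v\rangle~=~\EE_{I\in[k]^r}\sum_{a\in A^r}u(I,a)\,v(I,a).
\]
For $I=(i_1,\dots,i_r)$, write $x_I=(x_{i_1},\dots,x_{i_r})$. Let $\Phi(x)$ be the indicator function of
the atoms $(I,x_I)$, $I\in[k]^r$. It is a unit vector. If $x$ and $x'$ differ for at most one prover, then
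\begin{equation}
\label{eq:close}
	\|\Phi(x)-\Phi(x')\|^2~\le~2-2(1-1/k)^r~\le~2r/k~=~2/b^2 .
\end{equation}
Define the symmetric convex sets
\[
	K=\conv\{\pm\Phi(x)\mid x\in A^k\},\qquad K_Q=\conv\{\pm\Phi(x)\mid x\in X_Q\}.
\]
Every $u\in LK$ satisfies $\sum_a|u(I,a)|\le L$ for each $I$.

Let $\mathcal W$ be the set of averages of $t$ vectors of the form $\pm\Phi(x)$, with repetitions allowed.
Then $|\mathcal W|\le2^{ts}$, and Theorem~\ref{thm:jl} gives a map $\Pi$ into $\RR^d$ with $d=O(ts)$.
We write $\varphi(x)=\Pi\Phi(x)$. Since $t$ is even, $\mathcal W$ contains $\Phi(x)$ and
$(\Phi(x)-\Phi(x'))/2$. Hence
\begin{equation}
\label{eq:phi}
	\tfrac12\le\|\varphi(x)\|\le2,\qquad \|\varphi(x)-\varphi(x')\|\le2\|\Phi(x)-\Phi(x')\| .
\end{equation}
Maurey's sampling argument~\cite{Pis} extends the guarantee from $\mathcal W$ to $K$.

\begin{lemma}
\label{le:maurey}
	For each $u\in K$ we have
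	\[
		\|u\|~\le~2\|\Pi u\|+5/\sqrt t\qquad\text{and}\qquad \|\Pi u\|~\le~2\|u\|+5/\sqrt t .
	\]
\end{lemma}
\begin{proof}
	There is a distribution on the vectors $\pm\Phi(x)$ with mean $u$. The average $w$ of $t$
	independent samples satisfies $\EE\|w-u\|^2\le1/t$ and, by~\eqref{eq:phi}, $\EE\|\Pi(w-u)\|^2\le4/t$.
	Thus, for some $w\in\mathcal W$, the numbers $p=\|w-u\|$ and $q=\|\Pi(w-u)\|$ satisfy $p^2+q^2\le5/t$.
	By Cauchy--Schwarz, both $p+2q$ and $2p+q$ are at most $5/\sqrt t$. Finally,
	\[
		\|u\|\le2\|\Pi w\|+p\le2\|\Pi u\|+2q+p,\qquad \|\Pi u\|\le2\|w\|+q\le2\|u\|+2p+q. \qedhere
	\]
\end{proof}

\paragraph{The graph.}
For a query $Q$, consider the arrangement in $\RR^d$ of the hyperplanes $\varphi(x)^\perp$, $x\in X_Q$.
Its faces of dimensions $d$ and $d-1$ are the \DEF{cells} and the \DEF{facets} of $Q$.
For a facet $F$ with unit normal $\nu$, let $\area(F)=\gamma(F+\RR\nu)$. The areas of the facets on
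one hyperplane add up to $1$. If $f\colon\RR^d\to\{-1,1\}$ is constant on each cell, let $\per(f)$ be the
total area of the facets across which $f$ changes sign.

The graph $J_0$ has a vertex $(Q,P)$ for each query $Q$ and each cell $P$ of $Q$. This vertex is paired
with $(Q,-P)$. The edges have real weights, which are the sums of the following contributions.
\begin{itemize}
	\item[(i)] If a facet $F$ of $Q$ separates the cells $P$ and $P'$, we add $\area(F)/|E|^{\binom k2}$ to
		the weight between $(Q,P)$ and $(Q,P')$.
	\item[(ii)] Choose $Q$, $i\in[k]$, $Q^i$ and $g$ at random, and let $P$ and $P'$ be the cells of $Q$
		and $Q^i$ that contain $g$. To the weight between two distinct vertices we add $b$ times the
		probability that they are $(Q,P)$ and $(Q^i,P')$, in either order.
\end{itemize}
An antipodal cut of $J_0$ is the same as a family of odd functions $f_Q\colon\RR^d\to\{-1,1\}$, defined up
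to null sets, with $f_Q$ constant on each cell of $Q$. Its weight is
\begin{equation}
\label{eq:cost}
	\EE_Q\per(f_Q)~+~b\cdot\Pr_{Q,i,Q^i,g}\bigl[f_Q(g)\ne f_{Q^i}(g)\bigr].
\end{equation}

\begin{lemma}
\label{le:yes}
	If $\val(\Gamma)=1$, then $\AC(J_0)\le7$.
\end{lemma}
\begin{proof}
	A labeling that satisfies all edges gives an answer $x(Q)\in X_Q$ for each query. Let $f_Q(g)$ be the
	sign of $\langle g,\varphi(x(Q))\rangle$. Then $\per(f_Q)=1$.

	The answers $x(Q)$ and $x(Q^i)$ can differ only for prover $i$. By~\eqref{eq:close} and~\eqref{eq:phi},
	their images under $\varphi$ have norm at least $1/2$ and are at distance at most $2\sqrt2/b$.
	After normalization they are at distance at most $8\sqrt2/b$, so the angle between them is at most
	$4\sqrt2\,\pi/b$. The probability that $g^\perp$ separates them is this angle divided by $\pi$, which is
	less than $6/b$. Thus~\eqref{eq:cost} is at most $7$.
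\end{proof}

The converse takes three lemmata. The first one is the reason for using cells as vertices.

\begin{lemma}
\label{le:gradient}
	Let $f\colon\RR^d\to\{-1,1\}$ be constant on each cell of $Q$, and let $0<\alpha<1$. There is a function
	$M\ge0$ on $\RR^d$ with $\EE_gM(g)\le\sqrt\alpha\,\per(f)$ such that, for every $g$,
	\[
		\|Y_\alpha f(g)\|\le M(g)\qquad\text{and}\qquad Y_\alpha f(g)\in\Pi\bigl(2M(g)K_Q\bigr).
	\]
\end{lemma}
\begin{proof}
	For fixed $g$, let $p_g$ be the density of $z=\sqrt{1-\alpha}\,g+\sqrt\alpha\,\xi$. We have
	$\xi\,p_g(z)=-\sqrt\alpha\,\nabla p_g(z)$. Applying the divergence theorem in each cell, we obtain
	\[
		Y_\alpha f(g)~=~-\sqrt\alpha\int f\,\nabla p_g~=~2\sqrt\alpha\,\sum_F\nu_F\int_Fp_g .
	\]
	Here $F$ ranges over the facets across which $f$ changes sign, $\nu_F$ is the unit normal pointing to
	the side where $f=1$, and $\int_F$ is the surface integral. Put $M(g)=2\sqrt\alpha\sum_F\int_Fp_g$.
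	Each $\nu_F$ equals $\pm\varphi(x)/\|\varphi(x)\|$ for some $x\in X_Q$, and so lies in $\Pi(2K_Q)$
	by~\eqref{eq:phi}. This proves both claims about $Y_\alpha f(g)$.

	The average of $p_g$ over $g$ is the density of $\gamma$, whose integral over $F$ is
	$\area(F)/\sqrt{2\pi}$. Hence $\EE_gM(g)=\sqrt{2\alpha/\pi}\,\per(f)$.
\end{proof}

The next lemma turns vectors into lists of labels. The list depends only on the vector and not on the query.

\begin{lemma}
\label{le:lists}
	One can assign to each $y\in\RR^d$ a set $\List(y)\subseteq\Sigma$ of size at most $\Lambda$ so that the
	following holds. Let $Q$ be a query, let $y\in\Pi(LK_Q)$, and let $y^1,\dots,y^k$ be random vectors with
	\[
		\|y\|^2\ge\frac1{8\ell}\qquad\text{and}\qquad \frac1k\sum_{i\in[k]}\EE\|y^i-y\|^2\le\frac{2^{-18}}{\ell}.
	\]
	Then, with probability at least $1/2$ over these vectors and an independent random pair $i<j$,
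	the set $\List(y^j)\times\List(y^i)$ intersects $R_{e_{ij}}$.
\end{lemma}
\begin{proof}
	For $y'\in\RR^d$, take the $v\in LK$ that minimizes $\|\Pi v-y'\|$, breaking ties by smallest norm.
	Let $\List(y')$ consist of all labels that occur in some atom $(I,a)$ with $|v(I,a)|\ge\tau/2$.
	There are at most $k^r\cdot2L/\tau$ such atoms, and each contains fewer than $rk$ labels.
	Thus $|\List(y')|\le\Lambda$.

	Write $y=\Pi u$ with $u\in LK_Q$, and let $v^i$ be the minimizer for $y^i$. Put
	$\zeta=L/\sqrt t=10^{-4}/\ell$. Lemma~\ref{le:maurey}, applied to $u/L$, gives
	$\|u\|\ge(\|y\|-5\zeta)/2$, and therefore
	\[
		\|u\|^2~\ge~\frac1{33\ell}.
	\]
	Since $u$ was a candidate for $v^i$, we have $\|\Pi(v^i-u)\|\le2\|y^i-y\|$. Lemma~\ref{le:maurey},
	applied to $(v^i-u)/(2L)$, gives $\|v^i-u\|\le4\|y^i-y\|+10\zeta$. For random $i\in[k]$ it follows that
	\begin{equation}
	\label{eq:uv}
		\EE\|v^i-u\|^2~\le~32\cdot\frac{2^{-18}}{\ell}+200\zeta^2~\le~\frac1{3200\ell}.
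	\end{equation}

	Call an atom \DEF{large} if $|u(I,a)|\ge\tau$. Call it \DEF{stable} if it is large and
	$|v^i(I,a)|\ge\tau/2$ holds with probability at least $7/8$ over $i$ and $y^i$.
	The atoms that are not large contribute at most $\tau L=1/(100\ell)$ to $\|u\|^2$.
	If an atom is large but not stable, then
	\[
		\EE\bigl(v^i(I,a)-u(I,a)\bigr)^2~\ge~\tfrac18\cdot\tfrac14\,u(I,a)^2 .
	\]
	By~\eqref{eq:uv}, these atoms also contribute at most $1/(100\ell)$. Let $u^*$ agree with $u$ on the
	stable atoms and be zero elsewhere. Then
	\[
		\langle u^*,u\rangle~=~\|u^*\|^2~\ge~\frac1{33\ell}-\frac2{100\ell}~\ge~\frac1{100\ell}.
	\]

	As $u\in LK_Q$, some $x\in X_Q$ has $|\langle u^*,\Phi(x)\rangle|\ge1/(100\ell L)$. Let $T$ be the set
	of provers that occur in some $I$ for which $(I,x_I)$ is stable. All values of $u^*$ are at most $L$ in
	absolute value, so
	\[
		\frac1{100\ell L^2}~\le~\Pr_I\bigl[(I,x_I)\text{ is stable}\bigr]~\le~(|T|/k)^r .
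	\]
	The choice of $r$ gives $|T|>7k/8$.

	Let $\mathcal E(i,j)$ be the event that all labels of $x_j$ lie in $\List(y^i)$. For fixed $j\in T$
	and random $i$, it has probability at least $7/8$, by stability. For independent random $i,j\in[k]$, it
	thus has probability at least $49/64$. Consequently $\mathcal E(i,j)$, $\mathcal E(j,i)$ and $i\ne j$
	hold together with probability at least $34/64-1/k\ge1/2$. In this case, naming the two provers so that
	$i<j$, the pair $(x_{ij},x_{ji})\in R_{e_{ij}}$ belongs to $\List(y^j)\times\List(y^i)$.
\end{proof}

\begin{lemma}
\label{le:no}
	If $\val(\Gamma)\le2^{-\rho}$, then $\AC(J_0)>C$.
\end{lemma}
\begin{proof}
	Suppose that $(f_Q)$ is an antipodal cut for which~\eqref{eq:cost} is at most $C$. We first choose the
	amount of smoothing. Let $\psi(\alpha)=\EE_{Q,g}\|Y_\alpha f_Q(g)\|^2$. Each $f_Q$ is odd and so has
	variance $1$. By~\eqref{eq:var}, $\int_0^1\psi(\alpha)\,d\alpha/\alpha=1$. By~\eqref{eq:bessel} we have
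	$\|Y_\alpha f_Q(g)\|\le1$, and then Lemma~\ref{le:gradient} gives
	\[
		\psi(\alpha)~\le~\EE_{Q,g}\|Y_\alpha f_Q(g)\|~\le~C\sqrt\alpha .
	\]
	Hence the range $\alpha\le(4C)^{-2}$ contributes at most $1/2$ to the integral. On the remaining range,
	$d\alpha/\alpha$ has total mass $2\ln(4C)\le2\ell$. We can therefore fix $\alpha$ with
	$\psi(\alpha)\ge1/(4\ell)$.

	Write $y(Q,g)=Y_\alpha f_Q(g)$, and let $M(Q,g)$ be the function from Lemma~\ref{le:gradient}. Define
	\[
		B(Q,g)~=~\EE_{i,Q^i}\|y(Q^i,g)-y(Q,g)\|^2 .
	\]
	We have $\EE M\le C$. Applying~\eqref{eq:bessel} to $f_{Q^i}-f_Q$ and using~\eqref{eq:cost}, we also have
	$\EE B\le4C/b$. Since $\|y\|\le1$ and $\EE\|y\|^2\ge1/(4\ell)$, the event $\|y\|^2\ge1/(8\ell)$ has
	probability at least $1/(8\ell)$. By Markov's inequality, each of the conditions
	\[
		M\le32\ell C=L/2\qquad\text{and}\qquad B\le128\ell C/b=2^{-18}/\ell
	\]
	fails with probability at most $1/(32\ell)$. So all three hold with probability at least $1/(16\ell)$
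	over $(Q,g)$. When they do, Lemma~\ref{le:lists} applies to $y=y(Q,g)$ and $y^i=y(Q^i,g)$, where
	$Q^1,\dots,Q^k$ are sampled independently given $Q$. We conclude that
	\begin{equation}
	\label{eq:hit}
		\Pr\Bigl[\bigl(\List(y(Q^j,g))\times\List(y(Q^i,g))\bigr)\cap R_{e_{ij}}\ne\emptyset\Bigr]
		~\ge~\frac1{32\ell}.
	\end{equation}

	Fix the pair $i<j$, the vector $g$, and all edges of $Q$ except $e_{ij}$, in such a way
	that~\eqref{eq:hit} still holds over the remaining choices. The edge $e_{ij}$ is still uniform in $E$.
	The law of $Q^j$ depends on $e_{ij}$ only through its left end, and the law of $Q^i$ depends on $e_{ij}$
	only through its right end.

	This allows us to label $\Gamma$ at random. Independently of the other vertices, each left vertex samples
	$Q^j$ as if it were the left end of $e_{ij}$, and takes a random label from $\List(y(Q^j,g))$.
	Each right vertex does the same with $Q^i$. If a vertex is isolated or its list is empty, its label is
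	arbitrary. By~\eqref{eq:hit}, the expected fraction of satisfied edges is at least
	$1/(32\ell\Lambda^2)>2^{-\rho}$, a contradiction.
\end{proof}

It remains to compute the instance and to make the weights integral.

\begin{lemma}
\label{le:gap}
	Given a {\sc 3Sat} formula of size $n$ and an integer $C\ge2$, one can compute in time $n^{\poly(C)}$ an
	integer $\mu\ge1$ and an instance $J$ of {\sc AntipodalCut} with positive integer weights such that
	$\AC(J)\le9\mu$ if the formula is satisfiable, and $\AC(J)>C\mu$ otherwise. The number of vertices and
	the total weight of $J$ are at most
	\begin{equation}
	\label{eq:size}
		2^{O(C^{10}\log^{28}C)}\cdot n^{O(C^4\log^{12}C)} .
	\end{equation}
\end{lemma}
\begin{proof}
	We have $s=O(\ell^{12}C^4)$ and $d=O(\ell^{16}C^6)$. There are $|E|^{\binom k2}\le n^{O(\ell^{12}C^4)}$
	queries. Each has fewer than $2^s$ hyperplanes, and hence at most $2^{sd}$ cells. So $|V(J_0)|$ is bounded
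	as in~\eqref{eq:size}. The total weight of $J_0$ is at most $2^s+b$.

	The map $\Pi$ is computed in time $2^{\poly(C)}$. The cells and facets of a query are listed in time
	$2^{\poly(C)}$ by inserting the hyperplanes one at a time and using linear programming.
	Each contribution to a weight is a known rational multiple of the Gaussian measure of a rational polyhedral
	cone with at most $2^{s+1}$ bounding hyperplanes. To compute this measure within an error $\delta$, we
	truncate $\RR^d$ to a cube, divide it by a grid of side $h$, and add the measures of the grid cubes inside
	the cone. The grid cubes that meet a given hyperplane have total measure at most $h\sqrt d$. Hence
	$(2^sd/\delta)^{O(d)}$ grid cubes suffice.

	Let $\mu=|V(J_0)|^2$. By the previous paragraph, in time $n^{\poly(C)}$ we can replace each weight $w$ by an
	integer between $\mu w$ and $\mu w+2$. Discarding the edges of weight zero, we obtain $J$. We have
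	$\mu\,\AC(J_0)\le\AC(J)\le\mu\,\AC(J_0)+2\mu$, and Lemmas~\ref{le:yes} and~\ref{le:no} finish the proof.
\end{proof}

\section{From Antipodal Cut to Crossing Number}
\label{sec:crossing}

Let $J$ be an instance of {\sc AntipodalCut} with pairs $\{v_1,\bar v_1\},\dots,\{v_p,\bar v_p\}$ and positive
integer weights of total $m\ge1$. Put $W=m^2$. We extend $J$ to an edge-weighted graph $H=H(J)$ as follows.
\begin{itemize}
	\item[(i)] Add a cycle $Z=z_0z_1\dots z_{2p}z_0$ on new vertices.
	\item[(ii)] For each $i\in[p]$, join both $v_i$ and $\bar v_i$ to $z_{2i-2}$, $z_{2i-1}$ and $z_{2i}$.
	\item[(iii)] Give weight $W$ to all the new edges, which we call \DEF{heavy}.
\end{itemize}

\begin{lemma}
\label{le:cr}
	We have
	\[
		W\cdot\AC(J)~\le~\CR(H)~\le~W\cdot\AC(J)+W .
	\]
\end{lemma}
\begin{proof}
	For the upper bound, take an optimal antipodal cut $S$, and name the vertices so that
	$S=\{v_1,\dots,v_p\}$. Place
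	\[
		z_0,~v_1,\dots,v_p,~z_{2p},~\bar v_p,\dots,\bar v_1
	\]
	in this order and in general position on a circle. Draw $z_0z_{2p}$ and the edges of $J$ as chords.
	The chord $z_0z_{2p}$ is crossed exactly by the edges of the cut, which costs $W\cdot\AC(J)$.
	The crossings between edges of $J$ cost at most $m^2=W$.

	On the sphere, the exterior of the circle is a disk. Draw the path $z_0z_1\dots z_{2p}$ through it.
	This splits the disk into two parts, one with $v_1,\dots,v_p$ on its boundary and the other with
	$\bar v_1,\dots,\bar v_p$. In each part, these vertices come in the same order as their triples of neighbors
	on the path. Hence the edges of~(ii) can be added without crossings.

	For the lower bound, consider any drawing of $H$. If two heavy edges cross, the cost is at least
	$W^2\ge Wm\ge W\cdot\AC(J)$. Otherwise $Z$ is a simple closed curve. If $v_i$ and $\bar v_i$ were on the same
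	side of $Z$, we could keep only $Z$ and their six heavy edges, put a new vertex on the other side, and join
	it to $z_{2i-2},z_{2i-1},z_{2i}$. This would embed $K_{3,3}$ in the plane. Therefore the vertices of $J$
	inside $Z$ form an antipodal cut. Each edge of this cut crosses $Z$, so the cost is again at least
	$W\cdot\AC(J)$.
\end{proof}

\begin{theorem}
\label{thm:main}
	Let $0<\eps<1/10$. Unless NP has deterministic quasi-polynomial time algorithms, no algorithm running in
	polynomial, or even quasi-polynomial, time approximates the crossing number of $N$-vertex graphs within a
	factor $(\log N)^{1/10-\eps}$. Moreover, approximation within any constant factor is NP-hard.
\end{theorem}
\begin{proof}
	Given a formula of size $n$ and an integer $C\ge2$, compute $J$ and $\mu$ by Lemma~\ref{le:gap}, and let
	$G=H(J)^*$. The graph $G$ has $N=O(pm^2)$ vertices, so $N$ is bounded as in~\eqref{eq:size}, and $G$ is
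	constructed in time $n^{\poly(C)}$. By Lemma~\ref{le:cr},
	\begin{align*}
		\CR(G)~&\le~10\,\mu W&&\text{if the formula is satisfiable,}\\
		\CR(G)~&>~C\mu W&&\text{otherwise.}
	\end{align*}
	Thus an approximation within a factor $C/10$ decides satisfiability. For constant $C$, the reduction takes
	polynomial time, which proves the second statement.

	Now take $C=\lceil\log n\rceil$. The reduction takes quasi-polynomial time, and
	$\log N=O(C^{10}\log^{28}C)$. For all sufficiently large $n$ we have $(\log N)^{1/10-\eps}\le C/10$.
	A running time that is quasi-polynomial in $N$ is also quasi-polynomial in $n$. Hence an algorithm as in the
	first statement would solve {\sc 3Sat} in quasi-polynomial time.
\end{proof}

The \DEF{pair crossing number} of $G$ is the minimum, over all drawings, of the number of pairs of edges that
cross. The \DEF{odd crossing number} $\OCR(G)$ counts only the \DEF{odd pairs}, those that cross an odd number
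of times. To treat them we use the weak Hanani--Tutte theorem~\cite{CaN,PSS}: if every two edges of a drawing
cross an even number of times, then the graph has a plane embedding with the same cyclic order of edges around
each vertex.

\begin{corollary}
\label{cor:odd}
	Theorem~\ref{thm:main} also holds for the pair crossing number and for the odd crossing number.
\end{corollary}
\begin{proof}
	Both parameters lie between $\OCR(G)$ and $\CR(G)$, so it suffices to prove that
	$\OCR(H^*)\ge W\cdot\AC(J)$. Consider a drawing of $H^*$ with $\kappa$ odd pairs. For each heavy edge,
	independently, keep one of its $W$ paths at random. Keep all the paths that replace edges of $J$.
	Among the remaining edges, let $\kappa_1$ count the odd pairs between a heavy path and a path of $J$, and let
	$\kappa_2$ count those between two distinct heavy paths. Since $m\le W$, we have
	$\EE[\kappa_1+m\kappa_2]\le\kappa/W$. Fix a choice with $\kappa_1+m\kappa_2\le\kappa/W$.

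	If $\kappa_2\ge1$, then $\kappa\ge Wm\ge W\cdot\AC(J)$. Otherwise, every two heavy paths cross evenly.
	We regard them as edges; their self-crossings can be removed locally without affecting other crossings.
	The weak Hanani--Tutte theorem gives an embedding of the heavy edges with the same cyclic orders, and in it
	$Z$ separates $v_i$ from $\bar v_i$, as in Lemma~\ref{le:cr}. Hence, around $z_{2i-1}$, the edges to $v_i$
	and $\bar v_i$ alternate with the two edges of $Z$.

	Back in the given drawing, color the regions of the complement of $Z$ with two colors, so that the color
	changes whenever $Z$ is crossed. The edges from $z_{2i-1}$ to $v_i$ and $\bar v_i$ start in different colors
	and cross $Z$ evenly. So $v_i$ and $\bar v_i$ have different colors, and the colors define an antipodal cut.
	Each path that replaces an edge of this cut crosses $Z$ an odd number of times, and thus contributes to
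	$\kappa_1$. We get $\kappa/W\ge\kappa_1\ge\AC(J)$.
\end{proof}

\section{Conclusions}

Since {\sc AntipodalCut} has an $O(\sqrt{\log N})$-approximation~\cite{ACMM}, no reduction through it can be
expected to raise the exponent above $1/2$. Our exponent $1/10$ arises as follows, ignoring logarithmic factors.
A gap $C$ needs $k=C^2$ provers, so an answer has $s=C^4$ bits. Decoding needs dimension $d=C^2s$, and an
arrangement then has up to $2^{sd}=2^{C^{10}}$ cells.

The statement that one would most like to have is polylogarithmic hardness for cubic graphs under P$\not=$NP
alone. We have not proved it, and there are two separate obstacles. First, a query consists of $\binom k2$
independent edges, so the reduction is polynomial only for constant $C$. Second, Lemma~\ref{le:cr} relies on
exchanging $v_i$ and $\bar v_i$ across $Z$ at no cost. This is possible because the heavy edges meet at vertices
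of large degree, and it fails when these vertices are replaced by cubic grids as in~\cite{Cab}.

\end{document}
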